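\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\M}{\mathcal{M}_{-1}^\infty}
\newcommand{\X}{\mathcal{X}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Hol}{\mathcal{H}}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\ul}{\mathrm{ul}}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}

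\title{{\sc Teichm\"uller harmonic map flow and the Douglas--Plateau problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that Teichm\"uller harmonic map flow solves the Douglas--Plateau problem for oriented surfaces of any genus and with any number of boundary curves if the domain is given its complete hyperbolic metric. For arbitrary disjoint Jordan curves in $\R^n$, and any initial surface of finite energy that spans them, the flow has a unique global solution. This solution is smooth for positive times, preserves the Plateau boundary condition and converges along a sequence of times to a branched minimal surface, possibly of lower topological type, that spans all of the curves. If the curves are rectifiable then no energy is lost, and every min-max value of the energy is the area of such a surface.
\end{abstract}

\maketitle

\section{Introduction}
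Given disjoint Jordan curves $\Gamma_1,\ldots,\Gamma_k\subset\R^n$ and a compact surface $M$ with $k$ boundary curves, the Douglas--Plateau problem asks for a minimal surface of the type of $M$ that spans $\Gamma=\bigcup_i\Gamma_i$. Its solutions are the critical points of the Dirichlet energy
$$E(u,g)=\frac12\int_M\abs{du}_g^2\,dv_g,$$
viewed as a function of a metric $g$ and of a map $u$ which parametrises the curves $\Gamma_i$ weakly monotonically on $\partial M$.

The existence of solutions has been studied extensively. Minimisers were obtained by Douglas \cite{Douglas} and Courant \cite{Courant}, see also \cite{Jost,TT}, and it is well known that one has to allow the topological type to drop. The construction of unstable solutions goes back to Morse and Tompkins \cite{MT}, Shiffman \cite{Shiffman} and Courant \cite{Courant}. For regular curves a Morse theory was developed by Struwe \cite{Struwe-book} and, for higher genus, by Jost and Struwe \cite{JS}.

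A different question is whether there is a geometric flow that changes \emph{every} surface spanning $\Gamma$ into a solution. For closed surfaces Rupflin and Topping \cite{RT} introduced Teichm\"uller harmonic map flow, which for maps into $\R^n$ reads
\begin{equation}\label{eq:flow}
\pt u=\Delta_g u,\qquad \pt g=\tfrac{\eta^2}{4}P_g(\Rea\Phi(u,g)).
\end{equation}
Here $\eta>0$ is a fixed constant, $g$ is hyperbolic, $\Rea\Phi(u,g)=2u^*g_{\R^n}-\abs{du}_g^2\,g$ is the real part of the Hopf differential and $P_g$ is the $L^2$-orthogonal projection onto the real parts of holomorphic quadratic differentials. They proved in \cite{RT-neg} that for non-positively curved targets the flow stays smooth and decomposes each map into minimal surfaces.

For surfaces with boundary only partial answers are available. On the disc, Chang and Liu \cite{CL}, see also \cite{DS}, obtained weak solutions of a variational inequality under a three-point-condition. Rupflin \cite{R-cyl} constructed global weak solutions for cylinders that span $C^3$ curves, and proved subconvergence if the three-point-condition does not degenerate, compare also \cite{RS}. To prepare the case of surfaces of general type she introduced in \cite{R-bdry} hyperbolic metrics whose boundary curves cannot collapse, because their length and geodesic curvature have a fixed product $d>0$. Struwe's Plateau flow \cite{Struwe-flow} on the disc has better regularity properties than the variational inequalities, but does not build in the monotonicity of the boundary values, see \cite[Section 1.6]{Struwe-flow}. It was recently extended to general surfaces by Rupflin, Struwe and Wright \cite{RSW}. Their solutions, which may form bubbles, exist unless the metric degenerates in finite time. They subconverge if the injectivity radius stays bounded from below and the energy does not concentrate.

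Here we give an answer that needs no assumptions on the topological type, on the regularity of the curves or on the behaviour of the solution. We obtain it by moving the boundary curves to infinite distance: we consider \eqref{eq:flow} for \emph{complete} hyperbolic metrics on the interior of $M$, which is formally the case $d=\infty$ of \cite{R-bdry}. The heat equation then leaves the boundary values of $u$ unchanged. The freedom to reparametrise $\Gamma$ passes to the metric, which can now move in the direction of all square integrable holomorphic quadratic differentials, rather than only those that are real on the boundary. On the disc, for example, $g(t)$ is the pull-back of the Poincar\'e metric by a quasiconformal map $\phi_t$, so in conformal coordinates the boundary values are $u_0\circ\phi_t^{-1}$.

To be precise, let $M$ be a compact connected oriented surface of genus $\gamma\geq0$ with $k\geq1$ boundary curves, and let $\Si$ be its interior. We fix a smooth conformal structure on $M$ and let $\bar g$ be the corresponding complete hyperbolic metric on $\Si$. We denote by $\M$ the set of hyperbolic metrics on $\Si$ that are uniformly equivalent to $\bar g$ and have bounded derivatives of all orders with respect to $\bar g$. Every smooth conformal structure on $M$ is represented in $\M$. Conversely, for $g\in\M$ the surface $(\Si,g)$ is conformally the interior of a compact Riemann surface $M_g$. The identity of $\Si$ is quasiconformal and so extends to a homeomorphism, which we use to identify $M$ and $M_g$.

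We let $H^1_\Gamma$ be the set of maps $u\in H^1\cap C^0(M,\R^n)$ whose restriction to the $i$-th boundary curve is a weakly monotone parametrisation of $\Gamma_i$, $i=1,\ldots,k$. This set is non-empty for instance if the curves are rectifiable. We equip $\X:=H^1_\Gamma\times\M$ with the topology of $H^1(M)\times H^3_\ul$, where $\norm{h}_{H^m_\ul}:=\sup_{x\in\Si}\norm{h}_{H^m(B_1(x))}$. Our first main result shows that the flow never becomes singular.

\begin{thm}\label{thm:1}
Let $M$ be as above, let $\Gamma_1,\ldots,\Gamma_k\subset\R^n$ be any disjoint Jordan curves and let $\eta>0$. Then to any initial data $(u_0,g_0)\in\X$ there is a unique solution $(u,g):[0,\infty)\to\X$ of \eqref{eq:flow} with
\begin{equation}\label{eq:class}
u-u_0\in C^0_tH^1(\Si,g_0),\qquad \pt u\in L^2_{t,\mathrm{loc}}L^2(\Si,g_0),\qquad g-g_0\in C^1_tH^3(\Si,g_0).
\end{equation}
This solution is smooth on $\Si\times(0,\infty)$, has boundary values $u(t)\vert_{\partial M}=u_0\vert_{\partial M}$ and satisfies
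\begin{equation}\label{eq:energy}
\tfrac{d}{dt}E(u,g)=-\norm{\pt u}_{L^2(\Si,g)}^2-\eta^{-2}\norm{\pt g}_{L^2(\Si,g)}^2.
\end{equation}
Furthermore, $S_t(u_0,g_0):=(u,g)(t)$ defines a continuous semiflow on $\X$.
\end{thm}

By a \emph{minimal surface spanning $\Gamma$} we mean a pair $(X,v)$ of the following kind. The domain $X$ is a compact, possibly disconnected, Riemann surface with $k$ boundary curves and no closed components. The map $v\in H^1\cap C^0(X,\R^n)$ is harmonic and weakly conformal, and maps $\partial X$ homeomorphically onto $\Gamma$. In particular $v$ is a branched minimal immersion on each component. The genus of $X$ is the sum of the genera of its components. We say that $(X,v)$ is of \emph{lower type} if this genus is at most $\gamma$ and $X$ is not homeomorphic to $M$.

\begin{thm}\label{thm:2}
For every solution obtained in Theorem \ref{thm:1} there are times $t_j\to\infty$ and a minimal surface $(X,v)$ of genus at most $\gamma$ spanning $\Gamma$ so that $(u,g)(t_j)$ converges to $(X,v)$ in the following sense.

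There are a finite set $N\subset X$ and embeddings $f_j:X\setminus N\to M_{g(t_j)}$, mapping boundary to boundary, so that the pulled back conformal structures converge smoothly locally to that of $X$, and so that $u(t_j)\circ f_j\to v$ in $H^1_{\mathrm{loc}}$ in the interior of $X\setminus N$ and locally uniformly on $\partial X\setminus N$. Furthermore:
\begin{enumerate}
\item[(i)] We have $\Area(v)\leq\lim_{t\to\infty}E(u(t),g(t))$, with equality if the curves $\Gamma_i$ are rectifiable.
\item[(ii)] If $X$ is homeomorphic to $M$ then $N=\emptyset$ and the $f_j$ are diffeomorphisms. This holds in particular if $E(u_0,g_0)$ is less than the area of each minimal surface of lower type spanning $\Gamma$.
\end{enumerate}
\end{thm}

Part (ii) recovers Douglas' existence theorem by means of a flow. The absence of any loss of energy in part (i) allows us to use the flow also to find critical points that are not minimising.

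\begin{thm}\label{thm:3}
Suppose that the curves $\Gamma_i$ are rectifiable and let $\mathcal A$ be the set of areas of all minimal surfaces of genus at most $\gamma$ spanning $\Gamma$.
\begin{enumerate}
\item[(i)] If $\mathcal F$ is a non-empty family of non-empty compact subsets of $\X$ that is invariant under the maps $S_t$, then $\inf_{K\in\mathcal F}\max_KE\in\mathcal A$.
\item[(ii)] If $[a,b]\cap\mathcal A=\emptyset$, then $\{E\leq a\}\subset\X$ is a strong deformation retract of $\{E\leq b\}$.
\end{enumerate}
\end{thm}

Part (i) applies to any homotopy class of maps from a compact space to $\X$. It also applies to the paths that join two minimal surfaces in $\X$, as these are fixed by the flow, and then gives a mountain pass theorem for arbitrary genus and rectifiable curves.

\begin{rmk}
Our flow is not the one of \cite{R-cyl}, even for cylinders, and we prove nothing about flows in the classes of \cite{R-bdry} with $d<\infty$. We also do not claim that the limit in Theorem \ref{thm:2} is independent of the sequence of times.
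\end{rmk}

Several ingredients of the proofs have precedents. Short-time existence follows the scheme used for closed surfaces in \cite{R-exist}. The idea of excluding degeneration with a weighted energy is taken from \cite{RT-neg,R-cyl}. The compactness argument in Section \ref{sect:compact} is in the tradition of \cite{Courant,Jost,TT}. A Weil--Petersson gradient flow on the universal Teichm\"uller space, for a different functional, was studied in \cite{BBVW}. The main new difficulty is that our domains have infinite area, so that the $L^2$ control on $\pt g$ given by \eqref{eq:energy} does not by itself show that the maps become conformal up to the boundary. We resolve this in Proposition \ref{prop:conformal} by showing that almost all energy at time $t$ lies in a set of area $O(t)$.

Section \ref{sect:2} collects the required properties of the metrics in $\M$. We construct global solutions in Section \ref{sect:3}, analyse their asymptotic behaviour in Section \ref{sect:4} and combine these results to prove the theorems in Section \ref{sect:5}.

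\section{Hyperbolic surfaces with boundary curves at infinity}\label{sect:2}
For $g\in\M$ the ends of $(\Si,g)$ are funnels, unless $M$ is a disc, and the injectivity radius is bounded away from zero. By Hardy's inequality $H^1(\Si,g)=H^1_0(M)=H^1_0(M_g)$.

We recall the following consequences of the Margulis and Collar lemmas, see \cite[Chapter D]{BP} and \cite[Chapter 4]{Buser}. There is a universal $\eps_0\in(0,1)$ so that the thin part $\{\inj<\eps_0\}$ is a disjoint union of cylinders around simple closed geodesics. On the cylinder around a geodesic of length $\ell$ we have
\begin{equation}\label{eq:collar}
g=dr^2+\cosh^2r\,d\tau^2,\quad \tau\in\R/\ell\mathbb Z,\qquad \sinh(\inj)=\sinh(\tfrac\ell2)\cosh r.
\end{equation}
The function $\log\sinh(\inj)$ is $1$-Lipschitz, and a unit ball in the universal cover $\Hyp$ contains at most $C(1+\inj(x)^{-1})$ lifts of a point $x$. Denoting lifts by a tilde, we hence have for any tensor $F$
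\begin{equation}\label{est:lift}
\int_{B_1(\tilde x)}\abs{\tilde F}\,dv\leq C\int_{B_1(x)}(1+\inj^{-1})\abs F\,dv_g.
\end{equation}

For any metric $g$ we let $\Hol(g)$ be the space of symmetric $2$-tensors in $L^2(\Si,g)$ that are trace-free and divergence-free. These are the real parts of the square integrable holomorphic quadratic differentials. For $g\in\M$ they are bounded by a multiple of their $L^2$ norm, so the orthogonal projection $P_g$ onto $\Hol(g)$ is also defined for $F\in L^1$, by asking that $\langle P_gF,h\rangle_{L^2}=\int\langle F,h\rangle\,dv_g$ for all $h\in\Hol(g)$. The following estimates do not depend on the injectivity radius of the surface.

\begin{lemma}\label{lemma:proj}
There are universal constants $C,C_m$ so that for all $g\in\M$, $h\in\Hol(g)$, $x\in\Si$ and trace-free $F\in L^1(\Si,g)$
\begin{align}
\norm{\nabla^mh}_{L^2}&\leq C_m\norm h_{L^2}, & \sup_{B_1(x)}(\abs h+\abs{\nabla h})&\leq C(1+\inj(x)^{-1})\norm h_{L^1},\label{est:hol}\\
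\norm{P_gF}_{L^1}&\leq3\norm F_{L^1}, & \norm{P_gF}_{L^\infty}&\leq C\int_\Si(1+\inj^{-1})\abs F\,dv_g.\label{est:proj}
\end{align}
\end{lemma}

\begin{proof}
We use the unfolding identity
$$\int_\Si\int_{\Hyp}K(d(\tilde x,y))\tilde f(y)\,dv(y)\,dv_g(x)=\int_{\Hyp}K(d(\tilde x_0,y))\,dv(y)\cdot\int_\Si f\,dv_g,$$
valid for $K,f\geq0$ and any $\tilde x_0\in\Hyp$. Cauchy's estimates give $\abs{\nabla^mh}(x)\leq C_m\norm{\tilde h}_{L^1(B_1(\tilde x))}$. Squaring and unfolding yields the first claim, and \eqref{est:lift} yields the second.

For lifts to the unit disc $D$ the projection is given by Bers' reproducing formula \cite[Chapter III]{Kra}, which maps the quadratic differential $\phi\,dz^2$ to $\frac3\pi\int_D(1-\abs\zeta^2)^2(1-z\bar\zeta)^{-4}\phi(\zeta)\,dA(\zeta)\,dz^2$. In invariant terms this implies
$$\abs{P_gF}(x)\leq\frac3{4\pi}\int_{\Hyp}\cosh^{-4}\big(\tfrac12d(\tilde x,y)\big)\abs{\tilde F}(y)\,dv(y).$$
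The kernel has integral $3$, so unfolding gives the $L^1$ estimate. The right hand side is also at most $C\sup_y\norm{\tilde F}_{L^1(B_1(y))}$, so \eqref{est:lift} gives the $L^\infty$ estimate.
\end{proof}

The funnels provide a Poincar\'e inequality that is also uniform in $g$.

\begin{lemma}\label{lemma:poincare}
For all $g\in\M$ and $f\in H^1\cap L^\infty(\Si,g)$ we have
$$\norm f_{L^2}^2\leq4\norm{df}_{L^2}^2+4\pi\abs{\chi(M)}\cdot\norm f_{L^\infty}^2.$$
\end{lemma}

\begin{proof}
Let $r$ be the distance to the convex core, or to a point if $M$ is a disc. The vector field $Z=\tanh r\,\nabla r$ is Lipschitz with $\abs Z\leq1$, and $\Div Z\geq1$ on $\{r>0\}$. Hence $\int_{\{r>0\}}f^2\leq\int f^2\Div Z\leq2\norm f_{L^2}\norm{df}_{L^2}$. The claim follows since $\{r=0\}$ has area at most $2\pi\abs{\chi(M)}$.
\end{proof}

Finally we need to know how $P_g$ depends on $g$, also for metrics that are not hyperbolic. We prove the following lemma in the appendix.

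\begin{lemma}\label{lemma:dependence}
For all $m\geq3$ and $\delta>0$ there are $\eps_m,C_m>0$ so that the following holds for every $g_0\in\M$ with $\inj\geq\delta$, where all norms are computed with respect to $g_0$. On the ball $\U_m=\{g:\norm{g-g_0}_{H^m_\ul}<\eps_m\}$ the map $g\mapsto P_g\in L(L^1,H^m)$ is smooth, bounded by $C_m$ and $C_m$-Lipschitz. If $g\in\U_3$ and $g-g_0\in H^m$, then
\begin{equation}\label{est:tame}
\norm{P_gF}_{H^m}\leq C_m(1+\norm{g-g_0}_{H^m})\norm F_{L^1}.
\end{equation}
\end{lemma}

\section{Existence of global solutions}\label{sect:3}
We first show that solutions exist for as long as the injectivity radius stays away from zero, and then that it cannot tend to zero in finite time.

\begin{lemma}\label{lemma:short}
For all $\delta,E_0,\eta>0$ there is $T>0$ so that the claims of Theorem \ref{thm:1} hold on $[0,T]$ for all initial data in $\X$ with $\inj_{g_0}\geq\delta$ and $E(u_0,g_0)<E_0$. The solution satisfies $dv_{g(t)}=dv_{g_0}$ and $\norm{u^a(t)}_{L^\infty}\leq\norm{u_0^a}_{L^\infty}$ for each component $u^a$. For $t>0$ we have $du(t)\in H^m(\Si,g_0)$ for all $m$, with bounds that are locally uniform in $t$.
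\end{lemma}

\begin{proof}
We compute norms with respect to $g_0$ and allow constants to depend on $\delta,E_0,\eta$. Let $\mathcal G$ be the set of curves of metrics $g$ on $[0,T]$ with $g(0)=g_0$ and $\norm{g(t)-g(s)}_{H^3}\leq\Lambda\abs{t-s}$. This set is complete with respect to uniform convergence in $H^3$. We choose first $\Lambda$ large and then $T\leq1$ small, in particular so that these curves stay in $\U_3$.

For $g\in\mathcal G$, linear parabolic theory gives a unique solution $u$ of $\pt u=\Delta_gu$ with $u(0)=u_0$ and with the regularity stated in \eqref{eq:class}. It satisfies
\begin{equation}\label{eq:energy-lin}
\tfrac d{dt}E(u,g)=-\norm{\pt u}_{L^2(\Si,g)}^2-\tfrac14\int_\Si\langle\pt g,\Rea\Phi(u,g)\rangle_g\,dv_g\leq C\Lambda E(u,g),
\end{equation}
so $E(u,g)\leq2E_0$ if $T$ is small. By Lemma \ref{lemma:dependence} the curve
$$\Psi(g)(t):=g_0+\tfrac{\eta^2}4\int_0^tP_g(\Rea\Phi(u,g))\,ds$$
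hence lies in $\mathcal G$ if $\Lambda$ is large enough.

Consider next two such pairs $(u_i,g_i)$, $i=1,2$, where we allow different initial data as long as the metrics are in $\U_3$ and the energies are at most $2E_0$. We set
$$D:=\sup_{[0,T]}\norm{g_1-g_2}_{H^3_\ul}+\norm{d(u_1-u_2)(0)}_{L^2}.$$
The function $q=(u_1-u_1(0))-(u_2-u_2(0))$ takes values in $H^1(\Si,g_0)$ and solves
$$\pt q-\Delta_{g_1}q=(\Delta_{g_1}-\Delta_{g_2})u_2+\Delta_{g_1}(u_1(0)-u_2(0)),\qquad q(0)=0.$$
The right hand side is bounded by $CD$ in $H^{-1}$, since $H^3_\ul$ embeds into $C^1$. Testing with $q$ gives
\begin{equation}\label{est:diff}
\sup_{[0,T]}\norm q_{L^2}^2+\int_0^T\norm{d(u_1-u_2)}_{L^2}^2\,dt\leq CTD^2.
\end{equation}
Combined with Lemma \ref{lemma:dependence} this yields
\begin{equation}\label{est:contraction}
\int_0^T\norm{P_{g_1}(\Rea\Phi(u_1,g_1))-P_{g_2}(\Rea\Phi(u_2,g_2))}_{H^3}\,dt\leq CTD.
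\end{equation}
Thus $\Psi$ is a contraction for small $T$. Its fixed point gives a solution of \eqref{eq:flow}, for which \eqref{eq:energy-lin} reduces to \eqref{eq:energy}. Any other solution in the class \eqref{eq:class} also satisfies \eqref{eq:energy}, so its metric component lies in $\mathcal G$. This proves uniqueness.

By \eqref{est:tame} and induction, the iterates of $\Psi$ that start from the constant curve satisfy $\norm{g(t)-g_0}_{H^m}\leq e^{Ct}-1$, for every $m$ and some $C=C(m)$. The same then holds for the fixed point, and so $\pt g$ is bounded in every $H^m$. As $h=\pt g$ is trace-free and divergence-free, we have $\pt dv_g=0$ and
$$\pt K_g=\tfrac12(\Div\Div h-\Delta\tr h-K_g\tr h)=0,$$
so $g(t)\in\M$. Interior parabolic estimates, summed over a uniform cover of $\Si$, give the bounds on $du$ in $H^m$ for $t>0$. Smoothness in time follows by differentiating the two equations alternately and applying Lemma \ref{lemma:dependence} around $g(t)$.

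The $L^\infty$ bound follows by testing with $(\pm u^a-\norm{u_0^a}_{L^\infty})_+\in H^1(\Si,g_0)$. For $t>0$ the function $u(t)-u_0$ is uniformly continuous on $(\Si,g_0)$ and square integrable, so it tends to zero at infinity. Hence $u(t)\in H^1_\Gamma$, with the same boundary values as $u_0$.

Finally let $(u_j,g_j)$ be solutions whose initial data converge to $(u_0,g_0)$ in $\X$. For large $j$ they stay in $\U_3$ on $[0,T]$, after decreasing $T$ if necessary. By \eqref{est:diff} and \eqref{est:contraction}, $g_j\to g$ in $H^3_\ul$ and $u_j\to u$ in $L^2(M)$ uniformly in time, and $E(u_j,g_j)\to E(u,g)$ in $L^1(0,T)$. The energies are monotone, converge at $t=0$ and have a continuous limit, so they converge locally uniformly on $[0,T)$. For $t_j\to t<T$ the weak convergence $u_j(t_j)\rightharpoonup u(t)$ in $H^1(M)$ is therefore strong. Halving $T$ completes the proof.
\end{proof}

To control the thin part we use the weighted energy
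$$I(t):=\int_\Si w\abs{du}_g^2\,dv_g,\qquad w:=\max(1,\eps_0^2\,\iota^{-2}),\qquad \iota(x,t):=\inj_{g(t)}(x).$$
The weight is chosen so that its evolution cancels the effect that a stretching of a collar has on the radial derivative of $u$.

\begin{lemma}\label{lemma:weighted}
Let $(u,g)$ be a solution on $[0,T)$ with the properties of Lemma \ref{lemma:short} and with energy at most $E_0$. Then there is $C=C(\eta,E_0)$ so that for almost every $t>0$
$$I'(t)\leq CI(t)\qquad\text{and}\qquad\norm{\pt g(t)}_{L^\infty(\Si,g(t))}\leq CI(t).$$
\end{lemma}

\begin{proof}
Let $h=\pt g$. The second claim is immediate from \eqref{est:proj}. The same estimate gives $\norm h_{L^1}\leq C$, so by \eqref{est:hol}
\begin{equation}\label{est:h}
\sup_{B_1(x)}(\abs h+\abs{\nabla h})\leq C(1+\iota(x)^{-1}).
\end{equation}
Bochner's formula yields
$$\pt\abs{du}^2=\Delta\abs{du}^2-2\abs{\nabla du}^2+2\abs{du}^2-h(\nabla u,\nabla u),$$
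where the last term is summed over the components of $u$. The weight is locally Lipschitz in space and time, and $\abs{\nabla w}\leq2w$ by \eqref{eq:collar}. Hence $\int w\Delta\abs{du}^2\leq\int w\abs{\nabla du}^2+CI$. On the thick part we have $\abs h\leq C$ and $\pt w=0$ almost everywhere. As $dv_g$ does not depend on time, we obtain
\begin{equation}\label{est:I}
I'\leq CI-\int_\Si w\abs{\nabla du}^2+\int_{\{\iota<\eps_0\}}\big[\pt w\abs{du}^2-w\,h(\nabla u,\nabla u)\big].
\end{equation}

On the thin part we use the orthonormal frame $e_1=\partial_r$, $e_2=\partial_\tau/\cosh r$ and write $u_i=du(e_i)$ and $h_{ij}=h(e_i,e_j)$. Let $c$ be the shortest geodesic loop based at a point $x$ of the thin part, parametrised by arclength. It has length $2\iota$, so the first variation of length gives
$$\pt w=-2w\,\pt\log\iota=-w\fint_ch(c',c').$$
The circle $\{r=\mathrm{const}\}$ through $x$ has length at most $C\iota$ and geodesic curvature at most $1$. Hence $c$ meets it in $x$ at an angle of at most $C\iota$. It follows from \eqref{est:h} that $\abs{\pt w+wh_{22}}\leq Cw$. Since $h_{11}=-h_{22}$ we also have
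$$h_{22}\abs{du}^2+h(\nabla u,\nabla u)=2(h_{12}u_1+h_{22}u_2)\cdot u_2.$$
The last integrand in \eqref{est:I} is thus bounded by $Cw\abs{du}^2+Cw\,\iota^{-1}\abs{du}\abs{u_2}$.

The function $u_2$ has mean zero on each of these circles, on which $\iota$ and $w$ are constant. As $\abs{\nabla_{e_2}e_2}\leq1$, Wirtinger's inequality gives
$$\int_{\{\iota<\eps_0\}}w\,\iota^{-2}\abs{u_2}^2\leq C\int_{\{\iota<\eps_0\}}w\abs{e_2(u_2)}^2\leq C\int_\Si w\abs{\nabla du}^2+CI.$$
By Young's inequality the last integral in \eqref{est:I} is therefore at most $\int w\abs{\nabla du}^2+CI$, and the first claim follows.
\end{proof}

\section{Asymptotic analysis}\label{sect:4}
\subsection{Conformality up to the boundary}
The norm $\norm{\Rea\Phi}_{L^1}$ is conformally invariant. It measures the difference between energy and area, as
\begin{equation}\label{est:defect}
0\leq E(u,g)-\Area(u)\leq C\norm{\Rea\Phi(u,g)}_{L^1}.
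\end{equation}
We now show that this norm tends to zero along suitable times.

\begin{prop}\label{prop:conformal}
Let $(u,g)$ be a global solution with the properties of Lemma \ref{lemma:short}. Then there are times $t_j\to\infty$ so that the following holds for $(u_j,g_j)=(u,g)(t_j)$ and the harmonic maps $v_j:M_{g_j}\to\R^n$ with boundary values $u_0\vert_{\partial M}$:
$$\norm{d(u_j-v_j)}_{L^2(\Si,g_j)}\to0\qquad\text{and}\qquad\norm{\Rea\Phi(v_j,g_j)}_{L^1(\Si,g_j)}\to0.$$
\end{prop}

\begin{proof}
By \eqref{eq:energy} the squares of $\norm{\Delta_gu}_{L^2}$ and $\norm{\pt g}_{L^2}$ are integrable over $[0,\infty)$. We can hence choose $t_j\to\infty$ with
\begin{equation}\label{eq:times}
t_j^{1/2}\big(\norm{\Delta_gu}_{L^2}+\norm{\pt g}_{L^2}\big)(t_j)\to0,
\end{equation}
and we also have
\begin{equation}\label{eq:length}
L_j:=\int_0^{t_j}\norm{\pt g}_{L^2}\,dt=o(t_j^{1/2}).
\end{equation}
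Norms are computed with respect to $g_j$ unless stated otherwise. We write $\abs A$ for the area of a set $A$, which is independent of time, and set $F_j=\Rea\Phi(u_j,g_j)$.

\emph{Step 1: Comparison with the harmonic maps.} The functions $u_j-v_j\in H^1(\Si,g_j)$ are uniformly bounded, so Lemma \ref{lemma:poincare} gives
$$\norm{d(u_j-v_j)}_{L^2}^2=-\int(u_j-v_j)\cdot\Delta_{g_j}u_j\leq C\big(\norm{d(u_j-v_j)}_{L^2}+1\big)\norm{\Delta_{g_j}u_j}_{L^2}.$$
This proves the first claim and shows that $F_j-\Rea\Phi(v_j,g_j)\to0$ in $L^1$. The Hopf differential of $v_j$ is holomorphic and integrable, hence bounded, so its real part lies in $\Hol(g_j)$. By \eqref{est:proj} we conclude that
\begin{equation}\label{eq:almost-hol}
\norm{F_j-P_{g_j}F_j}_{L^1}\leq4\norm{F_j-\Rea\Phi(v_j,g_j)}_{L^1}\to0.
\end{equation}
It remains to show that $\norm{F_j}_{L^1}\to0$.

\emph{Step 2: The region where the metric has hardly moved.} The Lipschitz function
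$$\psi_j(x):=\int_0^{t_j}\abs{\pt g}_{g(t)}(x)\,dt$$
is such that $e^{-\psi_j}g_0\leq g(t)\leq e^{\psi_j}g_0$ for all $t\leq t_j$. On $\{\psi_j<1\}$ these metrics are hence uniformly equivalent, and $\abs{d\psi_j}\leq C\int_0^{t_j}\abs{\nabla\pt g}_{g(t)}\,dt$. Minkowski's inequality and \eqref{est:hol} yield
$$\norm{\psi_j}_{L^2}\leq L_j,\qquad\norm{d\psi_j}_{L^2(\{\psi_j<1\})}\leq CL_j.$$

Given $\eps>0$, we fix a smooth $\zeta:\Si\to[0,1]$ that equals $1$ outside of a compact set and is so that $\norm{\zeta\,du_0}_{L^2(\Si,g_0)}\leq\eps$. We then set
$$\varphi_j:=\zeta\cdot\min\big(1,(2-2\psi_j)_+\big).$$
By \eqref{eq:length} we have
\begin{equation}\label{est:cutoff}
\norm{d\varphi_j}_{L^2}^2+\abs{\{\varphi_j<1\}}=o(t_j),\qquad\norm{\varphi_j\,du_0}_{L^2}\leq C\eps.
\end{equation}
Here and below $C$ is independent of $\eps$ and $j$, and $j$ is large depending on $\eps$.

\emph{Step 3: Almost all energy lies in a set of area $O(t_j)$.} Let $\lambda_j=t_j^{-1/2}$. For a fixed component $a$ we let $\xi=u_j^a-u_0^a\in H^1(\Si,g_j)$ and consider its truncation $\hat\xi=\max(-\lambda_j,\min(\xi,\lambda_j))$. By \eqref{est:cutoff},
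$$\norm{d(\varphi_j\hat\xi)}_{L^2}\leq\norm{du_j}_{L^2}+\norm{\varphi_j\,du_0}_{L^2}+\lambda_j\norm{d\varphi_j}_{L^2}\leq C.$$
Lemma \ref{lemma:poincare} thus gives $\norm{\varphi_j\hat\xi}_{L^2}\leq C$, and so
$$\abs{\{\varphi_j=1,\ \abs\xi\geq\lambda_j\}}\leq C\lambda_j^{-2}=Ct_j.$$
Testing $\Delta_{g_j}u_j^a$ with $\varphi_j^2\hat\xi$, we find
\begin{align*}
\int_{\{\abs\xi<\lambda_j\}}\varphi_j^2\abs{du_j^a}^2
&=\int_{\{\abs\xi<\lambda_j\}}\varphi_j^2\langle du_j^a,du_0^a\rangle-2\int\varphi_j\hat\xi\,\langle du_j^a,d\varphi_j\rangle-\int\varphi_j^2\hat\xi\,\Delta_{g_j}u_j^a\\
&\leq C\eps+C\lambda_j\norm{d\varphi_j}_{L^2}+C\norm{\Delta_{g_j}u_j}_{L^2}=C\eps+o(1).
\end{align*}
The set $A_j:=\{\varphi_j<1\}\cup\bigcup_a\{\abs{u_j^a-u_0^a}\geq\lambda_j\}$ therefore satisfies
$$\abs{A_j}\leq Ct_j\qquad\text{and}\qquad\int_{\Si\setminus A_j}\abs{du_j}^2\leq C\eps+o(1).$$

Using $\abs{F_j}\leq C\abs{du_j}^2$ outside of $A_j$ and \eqref{eq:almost-hol} on $A_j$, we obtain
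$$\norm{F_j}_{L^1}\leq C\eps+\abs{A_j}^{1/2}\norm{P_{g_j}F_j}_{L^2}+o(1)\leq C\eps+Ct_j^{1/2}\norm{\pt g(t_j)}_{L^2}+o(1).$$
The middle term tends to zero by \eqref{eq:times}. As $\eps$ was arbitrary, this completes the proof.
\end{proof}

\subsection{Compactness of almost conformal harmonic maps}\label{sect:compact}
The next result no longer refers to the flow.

\begin{prop}\label{prop:compact}
Let $g_j\in\M$ and let $v_j\in H^1_\Gamma$ be harmonic on $X_j:=M_{g_j}$, with bounded energy and with $\norm{\Rea\Phi(v_j,g_j)}_{L^1}\to0$. Then a subsequence converges, in the sense of Theorem \ref{thm:2}, to a minimal surface $(X,v)$ of genus at most $\gamma$ spanning $\Gamma$. We have $\Area(v)\leq\liminf E(v_j,g_j)$, and $E(v_j,g_j)\to\Area(v)$ if the $\Gamma_i$ are rectifiable. If $X$ is homeomorphic to $M$ then $N=\emptyset$ and the $f_j$ are diffeomorphisms.
\end{prop}

For the last step of the proof we need the following form of the classical estimates for the area of harmonic surfaces, compare \cite{MT-area,Courant}.

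\begin{lemma}\label{lemma:area}
There is a bounded increasing function $\kappa:(0,\infty]\to\R^+$ with $\kappa(s)\to0$ as $s\to0$ so that the following holds. Let $\beta:\R\to\R^n$ be continuous and of bounded variation, let $\mu=\abs{d\beta}$ and let $V$ be the Poisson extension of $\beta$ to the upper half-plane. Then for all $\delta\in(0,\infty]$
$$\Area(V\vert_{\{0<y<\delta\}})\leq\iint\kappa\big(\delta/\abs{a-b}\big)\,d\mu(a)\,d\mu(b).$$
In particular, a harmonic disc whose boundary values have length $L$ has area at most $\kappa(\infty)L^2$.
\end{lemma}

\begin{proof}
With $z=x+iy$ we have $V_x=\frac1\pi\int\frac{y}{\abs{z-a}^2}\,d\beta(a)$ and $V_y=\frac1\pi\int\frac{b-x}{\abs{z-b}^2}\,d\beta(b)$. By antisymmetry
$$V_x\wedge V_y=\frac1{2\pi^2}\iint\frac{y\,(b-a)}{\abs{z-a}^2\abs{z-b}^2}\,d\beta(a)\wedge d\beta(b).$$
Integrating in $z$ and rescaling gives the claim for $\kappa(s)=\frac1{2\pi^2}\int_{\{0<y<s\}}y\abs z^{-2}\abs{z-1}^{-2}\,dx\,dy$, which is finite also for $s=\infty$.
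\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compact}]
The maps $v_j$ are uniformly bounded by the maximum principle. We fix three distinct points on each $\Gamma_i$ and mark one preimage of each of them on $\partial X_j$. As the $\Gamma_i$ are Jordan curves and the boundary values are weakly monotone, there is a function $\omega$ with $\omega(\delta)\to0$ as $\delta\to0$ so that the following holds.
\begin{enumerate}
\item[($*$)] If an arc $I\subset\partial X_j$ contains at most one marked point and the images of its endpoints have distance at most $\delta$, then $\diam v_j(I)\leq\omega(\delta)$. If the $\Gamma_i$ are rectifiable, also the length of $v_j\vert_I$ is at most $\omega(\delta)$.
\end{enumerate}

\emph{Step 1: The domains.} We double $X_j$, remove the $3k$ marked points and equip the result with its complete hyperbolic metric, which has area $2\pi(3k-2\chi(M))$. The reflection is an isometry, and we apply the Deligne--Mumford compactness theorem \cite[Section IV.5]{Hummel} in its symmetric form, compare \cite{Seppala}. A collapsing geodesic that meets $\partial X_j$ agrees with its mirror image and crosses $\partial X_j$ in exactly two points.

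Restricting to one half and passing to a subsequence, we thus obtain a compact, possibly disconnected, Riemann surface $Y$ and a finite set $N\subset Y$ of nodes. We also obtain collections $\mathscr E_j$ of disjoint simple closed curves in the interior of $X_j$ and simple arcs with endpoints on $\partial X_j$, and orientation preserving diffeomorphisms $f_j:Y\setminus N\to X_j\setminus\bigcup\mathscr E_j$, with the following properties.
\begin{enumerate}
\item[(a)] The preimages of the marked points do not depend on $j$. Near each point of $Y\setminus N$ there are conformal coordinates $z_j$ of $X_j$, with values in a fixed disc or half-disc, so that $z_j\circ f_j$ converges smoothly to a conformal coordinate of $Y$.
\item[(b)] The elements of $\mathscr E_j$ are the central curves $\{s=0\}$ of disjoint collars without marked points. These are conformal to cylinders $(-T_j,T_j)\times S^1$ or strips $(-T_j,T_j)\times[0,\pi]$, where $T_j\to\infty$. The two sides of a central curve correspond to two nodes.
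\item[(c)] For every $\Lambda$ there is a compact set $K\subset Y\setminus N$ so that, for large $j$, the complement of $f_j(K)$ is contained in the parts $\{\abs s<T_j-\Lambda\}$ of the collars.
\item[(d)] With nodes and marked points removed, the double of $Y$ is hyperbolic and has total area $2\pi(3k-2\chi(M))$.
\end{enumerate}

\emph{Step 2: Convergence away from the nodes.} Consider a half-disc as in (a) that contains at most one marked point. By the Courant--Lebesgue lemma each of its boundary points is surrounded by a half-circle of radius in $(\delta,\sqrt\delta)$ whose image has length at most $C\abs{\log\delta}^{-1/2}$. By ($*$) and the maximum principle the $v_j$ are hence equicontinuous up to the boundary in these coordinates.

A subsequence of $v_j\circ f_j$ thus converges to a map $v$, locally uniformly on $Y\setminus N$ and smoothly locally in the interior. The limit is bounded, harmonic and weakly conformal, with $\Area(v)=E(v)\leq\liminf E(v_j,g_j)$. It extends harmonically across the interior nodes, and so is constant on closed components of $Y$.

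Let $X$ be the union of the components of $Y$ on which $v$ is not constant. Its genus is at most $\gamma$, since $X\setminus N$ embeds into $M$. Moreover $v$ is not constant on any arc of $\partial X$. Otherwise it would extend harmonically across this arc by reflection, and conformality would force the holomorphic form $\partial v$ to vanish along the arc and hence identically.

\emph{Step 3: The strips are mapped to small sets.} Consider a strip as in (b) and a large number $\Lambda$. We can choose $s_\pm$ with $\pm s_\pm\in(T_j-\Lambda,T_j)$ so that the images of the cross-cuts $\{s_\pm\}\times[0,\pi]$ have length at most $C\Lambda^{-1/2}$. As the $\Gamma_i$ are disjoint, the two sides of the rectangle $R_j=[s_-,s_+]\times[0,\pi]$ lie on the same boundary curve of $X_j$.

The boundary orientation runs along these sides in opposite directions. The rest of this boundary curve therefore consists of two arcs, each of which joins the two endpoints of one cross-cut. One of these arcs contains at most one marked point. Its union with the two sides of $R_j$ is an arc that joins the endpoints of the other cross-cut and still contains at most one marked point. Applying ($*$) and the maximum principle we get
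\begin{equation}\label{est:strip}
\diam v_j(R_j)\leq\omega(C\Lambda^{-1/2})+C\Lambda^{-1/2}.
\end{equation}
If the $\Gamma_i$ are rectifiable, the length of $v_j\vert_{\partial R_j}$ satisfies a bound of the same form.

By (c) and \eqref{est:strip}, $v$ extends continuously to the boundary nodes. We also see that the endpoints of each arc $e\in\mathscr E_j$ lie on the same boundary curve, and so bound a unique arc $I_e\subset\partial X_j$ with at most one marked point. By \eqref{est:strip} and ($*$) we have $\diam v_j(I_e)\to0$.

\emph{Step 4: The limit spans $\Gamma$.} The endpoints of the arcs in $\mathscr E_j$ cut $\partial X_j$ into pieces that correspond to the components of $\partial Y\setminus N$. We may assume that the cyclic order of these pieces, and the set of pieces contained in each $I_e$, do not depend on $j$. We call a piece \emph{active} if it belongs to $X$. By Step 2 no piece contained in an $I_e$ is active. On the other hand each boundary curve of $X_j$ contains an active piece, as otherwise Steps 2 and 3 would show that the diameter of its image $\Gamma_i$ is zero.

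Let $J$ be an active piece that is not a whole boundary curve. With respect to the boundary orientation it ends at an endpoint $a$ of some $e\in\mathscr E_j$, whose other endpoint we call $b$. As $J\not\subset I_e$, the arc $I_e$ runs from $a$ to $b$. In $\partial Y$ the piece $J$ is followed, after a node, by the piece $J'$ that starts at $b$. This piece lies on the same component of $Y$ and so is active. It is the first active piece after $J$ on $\partial X_j$, since all pieces in between are contained in $I_e$.

Hence the active pieces of the $i$-th boundary curve of $X_j$, taken in their cyclic order, form exactly one boundary curve of $X$, and all boundary curves of $X$ arise in this way. The images of the omitted arcs $I_e$ shrink to points and \eqref{est:strip} controls the maps near the nodes. So $v$ restricts to a weakly monotone parametrisation of $\Gamma_i$ on this curve. It is a homeomorphism because $v$ is not constant on any arc. Thus $(X,v)$ is a minimal surface spanning $\Gamma$, and we obtain the claimed convergence by restricting $f_j$ to $X\setminus N$.

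Each omitted arc $I_e$ contains at most one marked point and is replaced by a node. The double of $X$ hence has at least $3k$ punctures, and hyperbolic area at least $2\pi(3k-2\chi(X))$. If $X$ is homeomorphic to $M$, then (d) shows that $Y=X$ and that there are no interior nodes. All pieces are then active, so $\mathscr E_j$ contains no arcs either, and $N=\emptyset$.

\emph{Step 5: No energy is lost for rectifiable curves.} By \eqref{est:defect} it suffices to show that $\limsup\Area(v_j)\leq\Area(v)$. We first consider the parts $\{\abs s<T_j-\Lambda\}$ of the collars. On a cylinder, let $\varphi$ be the cut-off function that is $1$ on this part and decays linearly to $0$ at the ends. Testing $\Delta v_j=0$ with $\varphi^2v_j$ gives
$$\int\varphi^2\abs{dv_j}^2\leq4\norm{v_j}_{L^\infty}^2\int\abs{d\varphi}^2\leq C\Lambda^{-1}.$$
On a strip, Step 3 and Lemma \ref{lemma:area} show that $\Area(v_j\vert_{R_j})\to0$ as $\Lambda\to\infty$, uniformly in $j$.

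We thus fix $\Lambda$ large and are left with the set $f_j(K)$ from (c). As the convergence is smooth in the interior, it remains to show that thin layers along the boundary have uniformly small area. We cover $K\cap\partial Y$ by finitely many half-discs $D_1^+$ for which the coordinates of (a) are defined on $D_3^+$.

Let $\beta_j$ be the product of the boundary values of $v_j$ with a fixed smooth function that is $1$ on $[-2,2]$ and is supported in $(-3,3)$, and let $V_j$ be its Poisson extension. The bounded harmonic functions $v_j-V_j$ vanish on $(-2,2)$ and so have uniformly bounded gradient on $D_1^+$. With $\mu_j=\abs{d\beta_j}$, Lemma \ref{lemma:area} therefore gives
$$\Area(v_j\vert_{D_1^+\cap\{y<\delta\}})\leq C\delta^{1/2}+\iint\kappa\big(\delta/\abs{a-b}\big)\,d\mu_j(a)\,d\mu_j(b).$$
The measures $\mu_j$ have bounded mass. By equicontinuity and ($*$) we also have $\mu_j(I)\to0$ as $\abs I\to0$, uniformly in $j$ and in the interval $I$. Splitting the integral at $\abs{a-b}=\delta^{1/2}$, we see that the right hand side tends to zero as $\delta\to0$, uniformly in $j$. This completes the proof.
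\end{proof}

\section{Proof of the main results}\label{sect:5}
\begin{proof}[Proof of Theorem \ref{thm:1}]
Repeated application of Lemma \ref{lemma:short} gives a unique solution on a maximal interval $[0,T)$, whose energy is non-increasing. Suppose that $T<\infty$ and fix $t_0\in(0,T)$. By Lemma \ref{lemma:weighted}, first $I(t)$ and then $\norm{\pt g}_{L^\infty}$ are bounded on $[t_0,T)$. The metrics $g(t)$ are hence uniformly equivalent to $g(t_0)$, so their injectivity radius is bounded away from zero. Lemma \ref{lemma:short} then extends the solution beyond $T$, a contradiction.

Any compact time interval is covered by finitely many applications of Lemma \ref{lemma:short}, which gives the remaining claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
We apply Proposition \ref{prop:compact} to the harmonic maps $v_j$ of Proposition \ref{prop:conformal}. The differences $u(t_j)-v_j$ vanish on the boundary and their energy tends to zero. Each component of $X$ has non-empty boundary, so Poincar\'e's inequality shows that $u(t_j)\circ f_j$ converges to the same limit $v$ as $v_j\circ f_j$.

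As $E(v_j,g_j)\to\lim_{t\to\infty}E(u(t),g(t))$, we obtain (i) and the first part of (ii). The second part follows from $\Area(v)\leq E(u_0,g_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
(i) Let $c=\inf_{\mathcal F}\max E$ and, given $\eps>0$, choose $K\in\mathcal F$ with $\max_KE\leq c+\eps$. The sets $\{z\in K:E(S_tz)\geq c\}$ are compact and decreasing in $t$. They are non-empty since $S_tK\in\mathcal F$. Hence there is $z\in K$ with $c\leq E(S_tz)\leq c+\eps$ for all $t$.

Proposition \ref{prop:conformal} now provides a pair $(v_\eps,g_\eps)\in\X$ for which $v_\eps$ is harmonic, $\abs{E(v_\eps,g_\eps)-c}\leq2\eps$ and $\norm{\Rea\Phi(v_\eps,g_\eps)}_{L^1}\leq\eps$. Letting $\eps\to0$ and applying Proposition \ref{prop:compact} gives $c\in\mathcal A$.

(ii) Let $E(z)\leq b$. By Theorem \ref{thm:2} the limit of $E(S_tz)$ lies in $\mathcal A$, and so is less than $a$. If $E(S_tz)$ is constant on an interval, then by \eqref{eq:energy} and uniqueness the solution is constant from then on. Hence $E(S_tz)$ is strictly decreasing as long as it is at least $a$. The first time $T(z)\geq0$ at which $E(S_tz)\leq a$ is therefore finite and depends continuously on $z$, and $(s,z)\mapsto S_{sT(z)}z$, $s\in[0,1]$, is the required deformation.
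\end{proof}

\section{Appendix}
It remains to show that the projection depends smoothly on the metric.

\begin{proof}[Proof of Lemma \ref{lemma:dependence}]
Let $T_gh=(\tr_gh,\Div_gh)$, so that $\Hol(g)$ is the kernel of $T_g$ in $L^2$. The space $H^m_\ul$ is an algebra that acts on $H^l$ for $\abs l\leq m$, and embeds into $C^1$. For $l\in\{0,m\}$ the operator $T_g:H^l\to H^l\times H^{l-1}$ hence depends smoothly on $g\in\U_m$, with bounded derivatives, if $\eps_m$ is small.

The conformal Killing operator $\mathcal DZ=L_Zg_0-(\Div Z)g_0$ of the hyperbolic metric $g_0$ takes values in the trace-free tensors and satisfies $\Div\mathcal D=\Delta-1$, for $\Delta=-\nabla^*\nabla$. As $\Delta-1:H^{l+1}\to H^{l-1}$ is an isomorphism,
$$R(f,\alpha):=\tfrac12fg_0+\mathcal D(\Delta-1)^{-1}(\alpha-\tfrac12df)$$
is a bounded right inverse of $T_{g_0}$ for both values of $l$. After decreasing $\eps_m$ we can invert $T_gR$ by the same Neumann series in both cases, and set
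$$Q_g:=\mathrm{Id}-R(T_gR)^{-1}T_g.$$
This is a projection onto $\ker T_g$ with $Q_gR=0$. Every $h\in\Hol(g)$ is thus the image under $Q_g$ of $h-RT_{g_0}h\in\Hol(g_0)$.

By \eqref{est:hol} the $L^2$ and $H^m$ norms are equivalent on $\Hol(g_0)$. So $A_g:=Q_g\vert_{\Hol(g_0)}$ is a smooth family of bounded operators $\Hol(g_0)\to H^m$, close to the inclusion, with image $\Hol(g)$. We hence have
$$P_g=A_g(A_g^*A_g)^{-1}A_g^*,$$
where $A_g^*$ is defined by $\langle A_g^*F,h\rangle_{L^2}=\int\langle F,A_gh\rangle_g\,dv_g$ for $h\in\Hol(g_0)$. Since $H^m\subset L^\infty$, the operators $A_g^*$ form a smooth and bounded family on $L^1$. This proves the first claim.

Let now $g\in\U_3$ with $g-g_0\in H^m$ and let $h=P_gF$, so that $\norm h_{C^1}\leq C\norm h_{H^3}\leq C\norm F_{L^1}$. We differentiate the elliptic system $T_gh=0$ and bound the commutators with Moser's product inequality. For $4\leq l\leq m$ this gives
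$$\norm h_{H^l}\leq C_l\big(\norm h_{H^{l-1}}+\norm{g-g_0}_{H^l}\norm h_{C^1}\big),$$
and \eqref{est:tame} follows by induction.
\end{proof}

\end{document}
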